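# The classification of Riemannian and sub-Riemannian geodesic orbit manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a normal form for all simply connected Riemannian and sub-Riemannian manifolds whose geodesics are orbits of one-parameter groups of isometries. In particular, we determine all geodesic orbit metrics for an arbitrary compact or reductive transitive group, all geodesic orbit nilmanifolds, and all geodesic orbit Carnot groups.

## 1. Introduction

We encode a sub-Riemannian structure on a connected manifold $M$ by its Hamiltonian $H$, a fibrewise quadratic function on $T^*M$. Such a function is *admissible* if it is positive semidefinite of constant rank and its distribution is bracket generating. Riemannian metrics are the positive definite case. A homogeneous $(M,H)$ is *geodesic orbit* (GO) if every normal geodesic is an orbit of a one-parameter group of isometries.

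The classification problem goes back to Kowalski and Vanhecke [KV], who solved it for Riemannian manifolds of dimension at most six. Podobryaev [P] posed it in sub-Riemannian geometry. The best previous results are the following.

* **Compact spaces.** After many partial classifications, such as [Ta, AN, CNN], Chen, Chen, Yan and Zhu [CCYZ] recently settled the case of a compact *simple* transitive group.
* **Nilmanifolds.** Gordon [G] proved that they have step at most two. Riehm [R] classified those of Heisenberg type, and Nikolayevsky and Ziller [NZ] the *non-singular* ones.
* **General Riemannian spaces.** Structure theorems, but no classification, are in [G, GN].
* **Sub-Riemannian spaces.** An, Yan, Zhang and Zhang [AYZZ] proved that the distribution and the nilradical have step at most two, so that all geodesics are normal. They also classified the compact simply connected spaces with simple isotropy group.

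We solve the problem in general. Theorem A is new for non-simple groups, Theorem B removes the non-singularity assumption, and Theorem C covers all GO manifolds.

### Reductive groups

A *pair* $(\mathfrak g,\mathfrak k)$ is a real Lie algebra with a subalgebra such that $\operatorname{ad}\mathfrak k$ generates a compact group. Let $P=\mathfrak k^\circ\subset\mathfrak g^*$ be the annihilator of $\mathfrak k$. A polynomial $f$ on $P$ is *central* if, for each $p\in P$, some representative of $df(p)\in\mathfrak g/\mathfrak k$ stabilizes $p$ in the coadjoint representation. The central polynomials form a graded algebra $\mathcal C(\mathfrak g,\mathfrak k)$. The admissible elements of its quadratic part $\mathcal C_2$ are exactly the Hamiltonians that are GO with respect to $\mathfrak g$ (Lemma 2.1).

If $\mathfrak l$ is reductive, then $\mathfrak k$ also lies in a compact form of $\mathfrak l$, and the complexification of $\mathcal C(\mathfrak l,\mathfrak k)$ is the same for both forms (§2). So it suffices to describe $\mathcal C$ for compact $\mathfrak l$, where we identify $\mathfrak l^*$ with $\mathfrak l$.

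Call a simple ideal $\mathfrak h$ of $\mathfrak k$ *special* if it is contained in a simple ideal $\mathfrak l_i$ of $\mathfrak l$ and $(\mathfrak l_i,\mathfrak h)$ is isomorphic to a standard embedding in Table 1. In the table, $t$ spans the centre of the centralizer of $\mathfrak h$ in $\mathfrak l_i$, and $Q_{\mathfrak q}$ is the squared norm of the projection to $\mathfrak q$.

**Table 1.**

| $\mathfrak l_i$ | $\mathfrak h$ | linear entry | quadratic entry |
|---|---|---|---|
| $\mathfrak{su}(d+q)$, $d>q\ge1$ | $\mathfrak{su}(d)$ | $t$ | |
| $\mathfrak{so}(2n)$, $n\ge5$ odd | $\mathfrak{su}(n)$ | $t$ | |
| $\mathfrak e_6$ | $\mathfrak{so}(10)$ | $t$ | |
| $\mathfrak{su}(2n+1)$, $n\ge2$ | $\mathfrak{sp}(n)$ | $t$ | $Q_{\mathfrak{su}(2n)}$ |
| $\mathfrak{sp}(n+1)$, $n\ge1$ | $\mathfrak{sp}(n)$ | | $Q_{\mathfrak{sp}(n)\oplus\mathfrak{sp}(1)}$ |
| $\mathfrak{so}(2n+1)$, $n\ge4$ even | $\mathfrak{su}(n)$ | | $Q_{\mathfrak{so}(2n)}$ |
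| $\mathfrak{so}(2n+1)$, $n\ge3$ odd | $\mathfrak{su}(n)$ | | $Q_{\mathfrak{so}(2n)}-\frac1nQ_{\mathfrak u(n)}$ |
| $\mathfrak{so}(9),\mathfrak{so}(10),\mathfrak{so}(11)$ | $\mathfrak{spin}(7)$ | | $Q_{\mathfrak{so}(8)}$ |
| $\mathfrak{so}(9)$ | $\mathfrak g_2$ | | $Q_{\mathfrak{so}(7)}$ |
| $\mathfrak{so}(8)$ | $\mathfrak g_2$ | | all invariant forms on $\mathfrak g_2^\perp$ |

**Theorem A.** *Let $(\mathfrak l,\mathfrak k)$ be a pair with $\mathfrak l$ compact.*

1. *$\mathcal C_1(\mathfrak l,\mathfrak k)$ is spanned by the centre of $\mathfrak l$ and the linear entries of the special ideals.*
2. *$\mathcal C_2(\mathfrak l,\mathfrak k)$ is spanned by the Killing forms of the $\mathfrak l_i$, the products of two elements of $\mathcal C_1$, and the quadratic entries of the special ideals.*

*All these functions are restricted to $P$. After complexification, the same holds for every reductive $\mathfrak l$.*

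### Nilpotent groups

A *block* is a Euclidean space $V_b$ with subspaces $\mathfrak k_b,\mathfrak e_b,\mathfrak f_b\subset\mathfrak{so}(V_b)$ as in Table 2.

**Table 2.**

| type | $V_b$ | $\mathfrak k_b$ | $\mathfrak e_b$ | $\mathfrak f_b$ |
|---|---|---|---|---|
| H | $\mathbb H^n$, $n\ge1$ | $\mathfrak{sp}(n)$ | $0$ or $\{w\mapsto Bwi: B=B^*,\ \operatorname{tr}B=0\}$ | $\operatorname{Im}\mathbb H$, on the right |
| C | $\mathbb C^n$, $n\ge3$ | $\mathfrak{su}(n)$ | a nonzero submodule of $\{w\mapsto B\bar w:B^T=-B\}$ | $\mathbb Ri$ |
| G | $\mathbb R^7\otimes\mathbb R^m$, $m\le2$ | $\mathfrak g_2$ | $\mathfrak{so}(7)\ominus\mathfrak g_2$ | $\mathfrak{so}(m)$ |
| S | $\mathbb R^8\otimes\mathbb R^m$, $m\le3$ | $\mathfrak{spin}(7)$ | $\mathfrak{so}(8)\ominus\mathfrak{spin}(7)$ | $\mathfrak{so}(m)$ |

In type C the submodule can be proper only for $n=4$.

A *nil datum* consists of:

* an orthogonal sum $V=V_0\oplus V_1\oplus\dots\oplus V_r$, where $V_1,\dots,V_r$ are blocks, $V_0$ is arbitrary, and $\mathfrak f_0=\mathfrak{so}(V_0)$;
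* a compact semisimple algebra $\mathfrak s$ and a homomorphism $\rho=(\rho_b):\mathfrak s\to\bigoplus_{b\ge0}\mathfrak f_b$, with $\rho_b=0$ on H-blocks with $\mathfrak e_b\ne0$;
* real numbers $c_b$, with $c_b=1$ unless $V_b$ is an H-block;
* a vector space $Z_0$ and a linear map $\tau=(\tau_b):Z_0\to\bigoplus_{b\ge0}\mathfrak f_b$ whose image commutes with $\rho(\mathfrak s)$, with $\tau_b(Z_0)$ abelian unless $V_b$ is an H-block.

Put $\mathfrak e=\bigoplus\mathfrak e_b$ and $Z=\mathfrak e\oplus\mathfrak s\oplus Z_0$. For $\zeta=(E,y,z)\in Z$ put
$$J_\zeta=E+\sum_b c_b\rho_b(y)+\tau(z)\in\mathfrak{so}(V).$$
Let $N$ be the simply connected group with Lie algebra $V\oplus Z^*$, where $Z^*$ is central, $[V,V]\subset Z^*$, and $\langle\zeta,[w,w']\rangle=\langle J_\zeta w,w'\rangle$. After left translation, a covector on $N$ is a pair $(v,\zeta)\in V\oplus Z$. Let $\beta$ denote a positive semidefinite quadratic form on $\mathfrak e\oplus\mathfrak s$ that is invariant under $\bigoplus\mathfrak k_b\oplus\mathfrak s$.

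**Theorem B.** *The left-invariant GO structures on simply connected nilpotent Lie groups are, up to isomorphism, exactly the admissible Hamiltonians*
$$\tfrac12|v|^2+\beta(E,y)+\beta_0(z)$$
*on the groups $N$ of nil data, where $\beta_0$ is any positive semidefinite form on $Z_0$.*

The Carnot groups are the case where $J$ is injective and $\beta=\beta_0=0$. Thus, contrary to [P, Proposition 1], not every step-two Carnot group is GO. For example, the span of four anticommuting complex structures admits no blocks and is not a subalgebra.

### The general case

Take a nil datum and a form $\beta$, together with:

* a simply connected homogeneous space $M_1$ of a connected group $L$, given by a reductive pair $(\mathfrak l,\mathfrak k)$, and an element $H_1\in\mathcal C_2(\mathfrak l,\mathfrak k)$;
* an action on $M_1$ of the simply connected group of $\mathfrak s$, commuting with $L$, with momentum map $\mu:T^*M_1\to\mathfrak s^*$;
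* a linear map from $Z_0^*$ to the centre of $\mathfrak l$.

Let $c\in Z_0^*$ act on $M_1\times N$ by $(\exp c,\exp(-c))$. Put
$$M=(M_1\times N)/Z_0^*,\qquad H=H_1+\tfrac12|v|^2+\beta(E,y)+\langle\mu,y\rangle, \tag{1}$$
where $H$ is evaluated on pull-backs of covectors of $M$. If $H$ is admissible, we call $(M,H)$ a *standard space*. Any of the ingredients may be trivial.

**Theorem C.** *A simply connected Riemannian or sub-Riemannian manifold is GO if and only if it is isometric to the product of a standard space and finitely many (possibly no) copies of*
$$S^7\times\mathbb R^7=(\mathrm{Spin}(7)\ltimes\mathbb R^7)/G_2,$$
*each with an arbitrary invariant admissible Hamiltonian.*

The pair $(\mathfrak l,\mathfrak k)$ has to remain a free parameter, since every normal homogeneous space is GO. We do not claim that the normal form is unique.

The proofs use Knop's theorem on the little Weyl group, the main theorem of the preprint [CCYZ], and three classical lists. These are stated in §3 and §4. The strategy of §6 is modelled on the work of Vinberg [V] and Yakimova [Y] on commutative spaces. The coupling in (1) is related to Storm's construction of naturally reductive spaces [St].

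## 2. The criterion

Let a compact connected group act linearly on a real vector space. Call a polynomial vector field *tangent* if it is tangent to all orbits. Invariant polynomials separate the orbits, so a field is tangent if and only if it annihilates them. This has three consequences.

* **(T1)** Tangent fields form a Lie algebra. A field that is not tangent fails to be tangent on a dense open set.
* **(T2)** If a direct summand of the module is scaled, the weight components of a tangent field are tangent.
* **(T3)** A linear tangent field preserves all submodules and all invariant quadratic forms.

A central polynomial $f$ is $\mathfrak k$-invariant. For invariant $f$, centrality means that the field on $P$ given by
$$\langle\dot p,a\rangle=\langle p,[df(p),a]\rangle\qquad(a\in\mathfrak g) \tag{2}$$
is tangent, for any lift of $df$ to $\mathfrak g$. Hence $\mathcal C(\mathfrak g,\mathfrak k)$ is the Poisson centre of $\mathbb R[P]^{\mathfrak k}$, and its formation commutes with complexification. The next criterion is essentially in [To, J, P].

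**Lemma 2.1.** *Let $K$ be compact and let $H$ be an invariant admissible Hamiltonian on $G/K$. All normal geodesics are orbits of one-parameter subgroups of $G$ if and only if $H\in\mathcal C_2(\mathfrak g,\mathfrak k)$.*

*Proof.* Centrality says that the Hamiltonian field is tangent to the $G$-orbits in $T^*(G/K)$. As the field is invariant, its trajectories are then orbits of one-parameter subgroups.

Conversely, the exponential map is regular on a nonempty open set of covectors [A]. The corresponding geodesics are not abnormal, so each has a unique normal lift $\lambda(t)$. If such a geodesic is $\exp(t\xi)K$, uniqueness gives $\exp(-s\xi)\lambda(t+s)=\lambda(t)$. So (2) is tangent on an open set, and (T1) applies. ∎

## 3. Proof of Theorem A

Suppose first that $\mathfrak l=\bigoplus\mathfrak l_i$ is compact semisimple, with Cartan subalgebra $\mathfrak t=\bigoplus\mathfrak t_i$. Let $R\subset\mathbb C[P]$ be the integral closure of the algebra of restrictions of $\operatorname{Ad}$-invariant polynomials.

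**Knop's theorem** ([K]; see also [L1, §1] and [L2, §§1, 3]). *There are a subspace $\Sigma\subset\mathfrak t^*_{\mathbb C}$ and a finite reflection group $\Gamma\subset GL(\Sigma)$, consisting of restrictions of elements of the Weyl group, such that $R\cong\mathbb C[\Sigma]^\Gamma$. The isomorphism sends $F|_P$ to $F|_\Sigma$ for every invariant $F$. The map $P_{\mathbb C}\to\operatorname{Spec}R$ is surjective.*

Since $R$ is normal and this map is surjective, every polynomial algebraic over $R$ belongs to $R$.

**Lemma 3.1.** $\mathcal C(\mathfrak l,\mathfrak k)\otimes\mathbb C=R$.

*Proof.* Choose $x\in P$ with stabilizer $\mathfrak l_x$ of minimal dimension. The skew form $\langle x,[\cdot,\cdot]\rangle$ then has maximal rank in a linear family, so every form of the family vanishes on its kernel $\mathfrak l_x$. This is the Duflo–Vergne argument, and it gives $[\mathfrak l_x,\mathfrak l_x]\subset\mathfrak k$.

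The centre of $\mathfrak l_x$ is spanned by the gradients at $x$ of the invariant polynomials. Therefore $f$ is central exactly when $df$ lies generically in the span of the differentials of the restricted invariants. By the Jacobian criterion, this means that $f$ is algebraic over them. ∎

**Proposition 3.2.** *The algebra $\mathcal C(\mathfrak l,\mathfrak k)$ is generated by the pull-backs of the algebras $\mathcal C(\mathfrak l_i,\mathfrak k\cap\mathfrak l_i)$.*

Losev [L2] uses a related reduction to compute Weyl groups.

*Proof.* The pull-backs are central by definition. Let $A_i\subset\Sigma^*$ be the image of $(\mathfrak t_i)_{\mathbb C}$. The $A_i$ are $\Gamma$-submodules with sum $\Sigma^*$.

Since $\Gamma$ is a reflection group, $\Sigma^*=(\Sigma^*)^\Gamma\oplus\bigoplus_jB_j$ with pairwise non-isomorphic nontrivial irreducible modules $B_j$. Moreover, $\mathbb C[\Sigma]^\Gamma$ is generated by $(\Sigma^*)^\Gamma$ and the algebras $S(B_j)^\Gamma$. By multiplicity one, each $B_j$ lies in some $A_i$. By averaging, $(\Sigma^*)^\Gamma=\sum A_i^\Gamma$. So $R$ is generated by the algebras $S(A_i)^\Gamma$.

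An element $f\in S(A_i)^\Gamma$ is integral over the invariants of $\mathfrak l_i$ alone. Hence it takes finitely many values on each fibre of the linear surjection $P\to(\mathfrak k\cap\mathfrak l_i)^\circ\subset\mathfrak l_i^*$. It therefore descends to a polynomial on the image. That polynomial is integral over the invariants, so Lemma 3.1 applies to it. ∎

The main theorem of [CCYZ] reads as follows in our notation.

> *For compact simple $\mathfrak l$, the Riemannian cometrics that are GO with respect to $\mathfrak l$ are the positive definite combinations of the Killing form, the squares of the linear entries, and the quadratic entries of the special ideals of $\mathfrak k$.*

Their twelve families arise by letting $\mathfrak k$ range between $\mathfrak h$ and its normalizer. Adding a multiple of the Killing form makes any form definite, so this determines $\mathcal C_2$. A linear function is central if and only if its square is. The only forms of rank one in the list are the multiples of $t^2$, so it also determines $\mathcal C_1$. Proposition 3.2 now proves Theorem A for semisimple $\mathfrak l$.

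Now let $\mathfrak l=\mathfrak z\oplus\mathfrak l'$ with centre $\mathfrak z$, and let $\mathfrak k'$ be the projection of $\mathfrak k$ to $\mathfrak l'$. The two pairs have the same special ideals, and the listed functions are central. A central $f$ restricts to a central function for $(\mathfrak l',\mathfrak k')$ on $P'=(\mathfrak k+\mathfrak z)^\circ$. After subtracting listed functions, we may assume $f|_{P'}=0$. If $f$ is linear, it then comes from $\mathfrak z$.

If $f$ is quadratic, write $f=\sum z_ab_a$, where the $z_a$ form a basis of $(\mathfrak z+\mathfrak k)/\mathfrak k$ and the $b_a$ are $\mathfrak k$-fixed. Write $P=P'\oplus P''$ with $P''$ a trivial module, and scale $P''$. By (T2), the field $\sum z_a(p'')\,b_a\cdot p'$ is tangent. Thus each $b_a$ is central for $(\mathfrak l',\mathfrak k')$, and so lies in the span of $\mathfrak z$ and the linear entries, modulo $\mathfrak k$. ∎

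## 4. Linear groups with the same orbits

If $\mathfrak q$ is a simple ideal of a reductive algebra $\mathfrak a$, we write $\mathfrak a^{\mathfrak q}$ for the complementary ideal. A vector as a subscript denotes a stabilizer.

**Lemma 4.1.** *Let $\mathfrak r$ be a proper subalgebra of a compact simple algebra $\mathfrak q$. The centralizer of a generic element of $\mathfrak q$ meets $\mathfrak r$ trivially.*

*Proof.* We may assume that the subgroup of $\mathfrak r$ is closed. A maximal torus acts almost effectively on the corresponding homogeneous space. Being abelian, it has finite principal stabilizer. ∎

**Lemma 4.2.** *Let $\mathfrak a\subset\mathfrak{so}(W)$ be irreducible, with a simple ideal $\mathfrak q$ such that $\mathfrak qw\subset\mathfrak a^{\mathfrak q}w$ for all $w$. Then $W=\mathbb H^n$, $\mathfrak a^{\mathfrak q}=\mathfrak{sp}(n)$ and $\mathfrak q=\operatorname{Im}\mathbb H$.*

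*Proof.* The algebra $\mathfrak a^{\mathfrak q}$ is irreducible and its commutant contains $\mathfrak q$. So the commutant is $\mathbb H$, and $W$ is a self-dual irreducible complex module. Let $w_\pm$ be unit vectors of highest and lowest weights $\pm\lambda$, and put $w=w_++w_-$. If $2\lambda$ is not a root, then $\mathfrak a^{\mathfrak q}w\perp iw$, contrary to the hypothesis. Twice a dominant weight is a root only for the standard module of $\mathfrak{sp}(n)$. ∎

We use three classical lists.

**(L1)** (Montgomery–Samelson, Borel.) The linear algebras transitive on a sphere are $\mathfrak{so}(n)$, $\mathfrak{su}(n)$, $\mathfrak u(n)$, $\mathfrak{sp}(n)\oplus\mathfrak f$ with $\mathfrak f\subset\operatorname{Im}\mathbb H$, $\mathfrak g_2$, $\mathfrak{spin}(7)$ and $\mathfrak{spin}(9)$.

**(L2)** [O] Up to automorphisms, a compact simple algebra is a sum of two proper subalgebras only in the following ways:

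* $\mathfrak{su}(2n)$ is $\mathfrak{sp}(n)$ plus $\mathfrak{su}(2n-1)$ or $\mathfrak u(2n-1)$, for $n\ge2$;
* $\mathfrak{so}(2n)$ is $\mathfrak{so}(2n-1)$ plus an algebra transitive on $S^{2n-1}$, for $n\ge4$;
* $\mathfrak{so}(7)$ is $\mathfrak g_2$ plus $\mathfrak{so}(5)$, $\mathfrak{so}(5)\oplus\mathfrak{so}(2)$ or $\mathfrak{so}(6)$.

**(L3)** [HH] Consider the nontrivial irreducible real modules of the algebras in (L2) whose principal stabilizer contains a simple algebra of rank at least 2. Up to automorphisms, they are $\mathbb C^{2n}$ for $\mathfrak{su}(2n)$, $\mathbb R^n$ for $\mathfrak{so}(n)$ with $n\ge6$, $\mathbb R^8$ for $\mathfrak{so}(7)$, and $\mathbb C^{16}$ for $\mathfrak{so}(10)$, the last with stabilizer $\mathfrak{su}(4)$. Also, $\mathfrak{so}(9)$ has zero principal stabilizer on $\Lambda^3\mathbb R^9$.

Linear groups with the same invariants were studied by Solomon [So]. We prove the statement that we need.

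**Lemma 4.3.** *Let $\mathfrak a\subset\mathfrak b\subset\mathfrak{so}(W)$, with $\mathfrak a$ irreducible and $\mathfrak aw=\mathfrak bw$ for all $w$. Then one of the following holds.*

1. *$[\mathfrak b,\mathfrak b]\subset\mathfrak a$.*
2. *$\mathfrak a$ is transitive on the sphere.*
3. *$W$ is a block of type G or S, with $\mathfrak a=\mathfrak k_b\oplus\mathfrak f_b$ and $\mathfrak b=\mathfrak k_b\oplus\mathfrak e_b\oplus\mathfrak f_b$.*

*Proof.* Suppose first that $\mathfrak a$ projects onto every simple ideal of $\mathfrak b$. If (1) fails, some simple ideal of $\mathfrak a$ is diagonal in two or more of them. Its Casimir operator is a scalar plus mixed terms. The sum of the mixed terms is traceless, and is nonzero on a highest weight vector. So this symmetric operator is not scalar, contradicting irreducibility.

Now let $\pi:\mathfrak b\to\mathfrak q$ be the projection to a simple ideal with $\pi(\mathfrak a)\ne\mathfrak q$. Since $\mathfrak b=\mathfrak a+\mathfrak b_w$, we have $\mathfrak q=\pi(\mathfrak a)+\mathfrak r$, where $\mathfrak r=\pi(\mathfrak b_w)$. If $\mathfrak r=\mathfrak q$ for all $w$, Lemma 4.2 gives (2). Otherwise, by (T1), we obtain a decomposition from (L2) for generic $w$. In particular, $\mathfrak r$ has a simple ideal $\mathfrak r'$ of rank at least 2.

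Write $W=\operatorname{Hom}_{\mathbb F}(\mathbb F^m,W_0)$, where $W_0$ is an irreducible $\mathfrak q$-module with commutant $\mathbb F$, and $\mathfrak b^{\mathfrak q}$ acts on $\mathbb F^m$. Then $\mathfrak r$ commutes with $ww^*$, so it preserves $\min(m,\dim_{\mathbb F}W_0)$ generic orthogonal $\mathbb F$-lines. The ideal $\mathfrak r'$ annihilates these lines.

Thus $W_0$ is in (L3). It is not $\mathbb C^{16}$, since $\mathfrak r'$ would then be $\mathfrak{so}(9)$ or $\mathfrak{su}(5)$. If $m=1$, we get (2). If $m\ge2$, then $\mathfrak r'$ annihilates two $\mathbb F$-independent vectors. Comparison with (L2) leaves two cases. (For $\mathfrak{so}(7)$ on $\mathbb R^8$, the stabilizer of two vectors is only $\mathfrak{su}(3)$.)

* $\mathfrak q=\mathfrak{so}(7)$ on $\mathbb R^7$. Then $\mathfrak r'=\mathfrak{so}(5)$, $m=2$ and $\pi(\mathfrak a)=\mathfrak g_2$.
* $\mathfrak q=\mathfrak{so}(8)$ on $\mathbb R^8$. Then $\mathfrak r\subset\mathfrak{so}(6)$, so $\pi(\mathfrak a)$ is transitive on $S^7$ and isomorphic to $\mathfrak{so}(7)$. Hence it is $\mathfrak{spin}(7)$. As $\dim\mathfrak r'\ge10$, we have $m\le3$.

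In both cases irreducibility forces $\mathfrak a$ to project onto $\mathfrak{so}(m)$, which gives (3). ∎

## 5. The normal form of $J$

Let a compact connected group with Lie algebra $\mathfrak a$ act orthogonally on $V$ and linearly on $Z$. Let $J:Z\to\mathfrak{so}(V)$ be linear and equivariant, and assume Gordon's condition
$$J_\zeta v\in\mathfrak a_\zeta v\qquad(\zeta\in Z,\ v\in V). \tag{3}$$
For use in §6, we allow some simple ideals $\mathfrak q$ of $\mathfrak a$ to be *marked*. This means that the adjoint module $\mathfrak q$ occurs exactly once in $Z$, and that an equivariant embedding $\mathfrak q\subset Z$ is given for which
$$(J_y-y)v\in(\mathfrak a^{\mathfrak q})_\zeta\, v\qquad(y\in\mathfrak q,\ v\in V,\ \zeta\in Z\text{ fixed by }\mathfrak q). \tag{4}$$

**Proposition 5.1.** *The triple $(V,Z,J)$ comes from a nil datum. The decomposition $Z=\mathfrak e\oplus\mathfrak s\oplus Z_0$ can be chosen invariant, and orthogonal for a given invariant positive semidefinite form $\beta$, so that:*

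* *$Z_0$ contains all fixed vectors;*
* *the marked ideals, with their given embeddings, are ideals of $\mathfrak s$;*
* *$\beta|_{\mathfrak e\oplus\mathfrak s}$ is invariant under $\bigoplus\mathfrak k_b\oplus\mathfrak s$.*

*Proof.* Identify $\mathcal J=J(Z)$ with an invariant $\beta$-orthogonal complement of $\ker J$. If $\zeta_1,\zeta_2$ lie in complementary submodules of $Z$, applying (3) to $\zeta_1\pm\zeta_2$ gives
$$J_{\zeta_1}v\in(\mathfrak a_{\zeta_1}\cap\mathfrak a_{\zeta_2})v. \tag{5}$$
Split $V$ orthogonally into irreducible summands $W$. By (3), $\mathcal J$ preserves each of them. Let $\mathfrak a_W$ and $\mathcal J_W$ be the images in $\mathfrak{so}(W)$. They also satisfy (3) and (5). Call $W$ *ordinary* if $\mathcal J_W\subset[\mathfrak a_W,\mathfrak a_W]+\mathbb RI_W$, where $I_W$ is zero or an invariant complex structure.

**Step 1.** *A summand that is not ordinary is a block with $\mathfrak k_b\subset\mathfrak a_W\subset\mathfrak k_b\oplus\mathfrak f_b$ and $\mathfrak e_b\subset\mathcal J_W\subset\mathfrak e_b\oplus\mathfrak f_b$.*

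Apply Lemma 4.3 to $\mathfrak a_W$ and the algebra generated by $\mathfrak a_W$ and $\mathcal J_W$. Case (1) is ordinary. The case $\mathfrak a_W=\mathfrak{spin}(9)$ is excluded by (3) and (L3), because $\mathfrak{so}(16)=\mathfrak{spin}(9)\oplus\Lambda^3\mathbb R^9$. By (L1), in the remaining cases $W$ is the space of a block, $\mathfrak a_W=\mathfrak k_b\oplus\mathfrak a'$ with $\mathfrak a'\subset\mathfrak f_b$, and
$$\mathcal J_W\subset\mathfrak k_b\oplus\mathfrak f_b\oplus\mathfrak e'.$$
Here $\mathfrak e'$ is $\operatorname{Herm}_0(n,\mathbb H)\otimes\operatorname{Im}\mathbb H$, $\Lambda^2\mathbb C^n$ or $\mathbb R^7$, according to the type. The three summands have no common $\mathfrak k_b$-constituent, so $\mathcal J_W$ splits accordingly.

Suppose that $\mathfrak k_b\subset\mathcal J_W$. By (5), every $E\in\mathcal J_W\cap(\mathfrak f_b\oplus\mathfrak e')$ satisfies $Ew\in(\mathfrak t+\mathfrak a')w$ for every Cartan subalgebra $\mathfrak t\subset\mathfrak k_b$. So $E$ preserves the real $\mathfrak t$-isotypic components of $W$. Its weights are therefore zero or twice a weight of $W$. Every nonzero submodule of $\mathfrak e'$ has other weights, so $\mathcal J_W\cap\mathfrak e'=0$.

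In types C, G and S this makes $W$ ordinary. In type H, given $w\ne0$ and an imaginary quaternion $q\neq0$, we can choose $\mathfrak t$ with $\mathfrak tw=\mathbb Rwq$. Thus $\mathcal J_W\cap\mathfrak f_b\subset\mathbb Rq+\mathfrak a'$ for every such $q$. This intersection therefore lies in $\mathfrak a'$, and $W$ is ordinary again. Hence $\mathcal J_W\cap\mathfrak k_b=0$.

In type H we have $\mathcal J_W\cap\mathfrak e'=\operatorname{Herm}_0\otimes Y$ with $Y\subset\operatorname{Im}\mathbb H$, and it remains to show $\dim Y\le1$. Write $Ew=B_1wi+B_2wj+B_3wk$. The function $\sum_a\langle B_aw,w\rangle^2$ of $(E,w)$ is invariant, so by (3) it is constant along $\dot w=Ew$. If $\dim Y\ge2$, we may assume $i,j\in Y$. In the first two coordinates take
$$B_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad B_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad B_3=0,\quad w=\begin{pmatrix}2\\ j\end{pmatrix}.$$
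The derivative is $4\langle B_1w,w\rangle\langle B_1w,Ew\rangle=-48$, a contradiction.

**Step 2.** *The blocks with $\mathfrak e_b\ne0$ split off.*

For a simple ideal $\mathfrak h$ of $\mathfrak a$, let $V_{\mathfrak h}$ be the sum of those summands from Step 1 for which $\mathfrak e_b\ne0$ and $\mathfrak h$ maps onto $\mathfrak k_b$. They all have the same type. Suppose $V_{\mathfrak h}\neq0$, and let $\mathfrak e_{\mathfrak h}\subset\mathcal J$ be the $\mathfrak h$-isotypic component of the type of $\mathfrak e_b$. This type is neither trivial nor adjoint, so by Step 1, $\mathfrak e_{\mathfrak h}$ vanishes on $V_{\mathfrak h}^\perp$. We show that $(V_{\mathfrak h},\mathfrak e_{\mathfrak h})$ is a single block. Let $0\ne E\in\mathfrak e_{\mathfrak h}$.

In types C and H, suppose that $V_{\mathfrak h}$ has two summands $\mathbb F^n$. The modulus of the Hermitian product of the two components is invariant, so $\exp tE$ preserves it. By the equality case of the Cauchy–Schwarz inequality, $\exp tE$ maps $\mathbb F$-lines to $\mathbb F$-lines in each summand. Then $E$ acts on each summand by an element of $\mathfrak k_b\oplus\mathfrak f_b$, a contradiction.

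In types G and S, $V_{\mathfrak h}=\mathbb R^n\otimes\mathbb R^m$ with $n=7$ or $8$, and $\mathfrak a$ acts through $\mathfrak h\oplus\mathfrak{so}(m)$. So $\exp tE$ preserves the tensors of rank one, and $E\in\mathfrak{so}(n)\oplus\mathfrak{so}(m)$. Hence $\mathfrak e_{\mathfrak h}=\mathfrak{so}(n)\ominus\mathfrak h$.

Up to scale, $E$ is multiplication by $i$ on a subspace $\mathbb C^d\subset\mathbb R^n$ and zero on its complement, where $d=3$ or $4$. Its centralizer in $\mathfrak h$ is $\mathfrak{su}(d)$. If $m\ge d$, take a tensor with image $\mathbb R^d\subset\mathbb C^d$. The complex volume form is real on this image. This property is preserved by $SU(d)\times SO(m)$ but not by $\exp tE$, contradicting (3). So $m<d$.

Thus $\mathcal J=\mathfrak e\oplus\mathcal J_0$, where $\mathfrak e=\bigoplus\mathfrak e_{\mathfrak h}$ and $\mathcal J_0$ is the sum of the remaining isotypic components. On each of these blocks, $\mathcal J_0$ acts through $\mathfrak f_b$.

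Every further summand with $\mathfrak{sp}(n)\subset\mathfrak a_W\subset\mathfrak{sp}(n)\oplus\operatorname{Im}\mathbb H$ and $\mathcal J_W\subset\operatorname{Im}\mathbb H$, ordinary or not, is declared an H-block with $\mathfrak e_b=0$. The remaining summands are ordinary and form $V_0$. Let $V'$ be the sum of $V_0$ and the blocks of types G and S. For each summand $W\subset V'$,
$$\mathcal J_0|_W\subset[\mathfrak a_W,\mathfrak a_W]+\mathbb RI_W. \tag{6}$$

**Step 3.** *Let $\mathfrak q$ be a simple ideal of $\mathfrak a$ that is marked, or whose adjoint isotypic component in $\mathcal J_0$ is nonzero on $V'$. Then $\mathfrak q$ occurs at most once in $\mathcal J$, and $J_y=y$ on $V'$ for a suitable embedding $\mathfrak q\subset Z$. If $\mathfrak q$ is marked, the given embedding works.*

Fix a generic $\mathfrak q$-fixed $\zeta\in Z$. We claim that each summand $W\subset V'$ on which $\mathfrak q$ acts nontrivially contains a vector $w_W$ for which the subalgebra
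$$\mathfrak r_W=\{y\in\mathfrak q: yw_W\in(\mathfrak a^{\mathfrak q})_\zeta w_W\}$$
is proper. Otherwise Lemma 4.2 gives $W=\mathbb H^n$ and $\mathfrak a_W=\mathfrak{sp}(n)\oplus\mathfrak q$. As $W$ is ordinary and is not an H-block, $\mathfrak{sp}(n)\subset\mathcal J_W$. Then $(\mathfrak a^{\mathfrak q})_\zeta$ acts on $W$ through a Cartan subalgebra of $\mathfrak{sp}(n)$, and a weight vector has the required property after all.

On each such $W$, a copy of $\mathfrak q$ in $Z$ acts by $J_y=c_Wy$, by (6). On the other summands of $V'$ it acts by zero. If $\mathfrak q$ is marked, (4) gives $(c_W-1)\mathfrak q\subset\mathfrak r_W$, so $c_W=1$.

Otherwise choose a copy in $\mathcal J_0$ with some $c_W\ne0$, and a generic $y\in\mathfrak q$. Apply (5) to $y$, $\zeta$ and $v=\sum w_W$. We obtain an element of $\mathfrak a$ whose $\mathfrak q$-component $y_0$ commutes with $y$ and satisfies $c_Wy-y_0\in\mathfrak r_W$ for every $W$. By Lemma 4.1, $y_0=c_Wy$. So all the $c_W$ are equal, and we rescale the embedding to make them $1$. If there were a second copy of $\mathfrak q$, we could add any element $y'$ of it to $\zeta$ in (5). Then $y_0=y$ would commute with every $y'$, which is impossible.

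**Step 4.** Let $\mathfrak s\subset Z$ be the sum of the ideals in Step 3. Let $Z_0$ be the sum of the remaining isotypic components of $\mathcal J_0$ and the unmarked isotypic components of $\ker J$.

On $V'$, let $\rho$ be the action of $\mathfrak s$. By Step 3 it equals $J|_{\mathfrak s}$, so it takes values in $\bigoplus\mathfrak f_b$. By (6), $J(Z_0)$ acts on each $W\subset V'$ by multiples of $I_W$. So on $V'$ it is abelian and commutes with $\rho$.

Now consider a block of type C or H, on which $\mathfrak s\oplus Z_0$ acts through $\mathfrak f_b$. Suppose that a simple ideal $\mathfrak q$ of $\mathfrak s$, as an ideal of $\mathfrak a$, acts on it as $\operatorname{Im}\mathbb H$. Let $\rho_b$ be this action, extended by zero on the other ideals. Equivariance gives $\mathfrak e_b=0$ and $J|_{\mathfrak s}=c_b\rho_b$ on $V_b$. Also $J(Z_0)$ vanishes on $V_b$, since it contains no copy of $\mathfrak q$. If there is no such ideal, then $J(\mathfrak s)$ vanishes on $V_b$, and we put $\rho_b=0$.

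With $\tau=J|_{Z_0}$, this is a nil datum. The statements about $\beta$ hold because distinct isotypic components are orthogonal. ∎

## 6. Proofs of Theorems B and C

### The listed spaces are GO

Take a standard space. Let $\tau'$ be the part of $\tau$ on $V_0$ and on the blocks of types G and S. For C-blocks with $n$ odd, enlarge $\mathfrak k_b$ to $\mathfrak u(n)$. This preserves $\beta$, since $\mathfrak e_b$ is then irreducible.

The algebra $\mathfrak a=\mathfrak s\oplus\tau'(Z_0)\oplus\bigoplus\mathfrak k_b$ acts on $V$, with $\mathfrak s$ acting by $\rho$. It acts on $Z$ through the natural actions of $\mathfrak s$ on $\mathfrak s$ and of $\mathfrak k_b$ on $\mathfrak e_b$. The map $J$ is equivariant, so $\mathfrak a$ acts on $N$ by infinitesimal automorphisms. It acts on $M_1$ through $\mathfrak s$. Together with $L$ and $N$, it generates a group that preserves (1) and commutes with $Z_0^*$.

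Given $\zeta=(E,y,z)$ and $v$, we claim that there are $D_b\in\mathfrak k_b$ such that
$$D=y+\tau'(z)+\sum D_b\quad\text{satisfies}\quad D\zeta=0,\quad Dv=J_\zeta v. \tag{7}$$
We need $D_b$ to commute with $E_b$ and to satisfy $D_bv_b=(E_b+F_b)v_b$. Here $F_b$ is a given element of $\mathfrak f_b$ in types H and C, and $F_b=0$ in types G and S.

* **Type H.** Diagonalize the Hermitian matrix of $E_b$. The skew operator $E_b+F_b$ preserves each coordinate line. The algebra $\mathfrak{sp}(1)^n$ commutes with $E_b$ and is transitive on products of spheres in these lines.
* **Type C.** The normal form of a skew complex matrix splits $\mathbb C^n$ into $E_b$-invariant planes, together with a line in $\ker E_b$ if $n$ is odd. Use $\mathfrak{su}(2)$ on each plane and $\mathfrak u(1)$ on the line in the same way.
* **Types G and S.** If $E_b\ne0$, it is a multiple of $i$ on $\mathbb C^d$, as in Step 2 of §5. The projections to $\mathbb C^d$ of the $m<d$ components of $v_b$ lie in a complex hyperplane. On this hyperplane $E_b$ agrees with an element of $\mathfrak{su}(d)$.

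This proves (7). Modulo the infinitesimal actions of $L$ and $N$, the Hamiltonian field of (1) consists of the field of $y$ on $T^*M_1$ and the field $\dot v=J_\zeta v$, $\dot\zeta=0$ on $T^*N$. By (7), at the given point this is the field of $D$. So the Hamiltonian field is tangent to the orbits of the group, and $M$ is GO. Taking $M_1=Z_0^*$ gives the spaces of Theorem B.

The invariants of $G_2$ on $\mathbb R^7\oplus\mathbb R^7$ are generated by the three inner products. Their Poisson brackets are cubic invariants, hence zero. So every invariant Hamiltonian on $S^7\times\mathbb R^7$ is central. Finally, products of GO spaces are GO.

### Every GO space is listed

Let $M=G/K$ be simply connected and GO, where $G$ is the identity component of the isometry group. It is a Lie group and $K$ is compact [CL]; also $K$ is connected. Let $h:P\to\mathfrak g$ be a $K$-equivariant linear lift of $dH$. Then $\mathfrak k+hP$ generates $\mathfrak g$. Since $H$ is semidefinite, every subspace $Y\supset\mathfrak k$ satisfies
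$$Y+h(Y^\circ)=Y+hP. \tag{8}$$
Indeed, both sides have annihilator $Y^\circ\cap\ker H$.

Let $\mathfrak n$ be the nilradical of $\mathfrak g$ and $\mathfrak z$ its centre. Compactness of $K$ and effectiveness give $\mathfrak k\cap\mathfrak n=0$.

**Step 1: the nilradical.** For an ideal $\mathfrak i\subset\mathfrak n$ of $\mathfrak g$, let $\mathfrak g(\mathfrak i)\supset\mathfrak k$ be the subalgebra of elements whose action on $\mathfrak i^*$ is tangent to the $K$-orbits. Every $\eta\in\mathfrak i^*$ extends to some $p\in P$, and $(hp)\eta\in\mathfrak k\eta$ for every such extension. Subtracting two extensions gives $h((\mathfrak k+\mathfrak i)^\circ)\subset\mathfrak g(\mathfrak i)$. By (8) and bracket generation,
$$\mathfrak g=\mathfrak g(\mathfrak i)+\mathfrak i.$$

Take $\mathfrak i=[\mathfrak n,\mathfrak n]$. A subalgebra of $\mathfrak n$ that maps onto $\mathfrak n/[\mathfrak n,\mathfrak n]$ equals $\mathfrak n$, so $\mathfrak n\subset\mathfrak g(\mathfrak i)$. By (T3), $\mathfrak n$ acts on $\mathfrak i$ by skew nilpotent operators. Hence $[\mathfrak n,\mathfrak n]\subset\mathfrak z$, as was shown in [G, AYZZ]. In the same way, $\hat{\mathfrak l}=\mathfrak g(\mathfrak n)$ satisfies $\hat{\mathfrak l}\cap\mathfrak n=\mathfrak z$.

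The space $\hat{\mathfrak l}+hP$ is the sum of $\hat{\mathfrak l}$ and a $K$-submodule of $\mathfrak n$. By (T3) it is a subalgebra, so it equals $\mathfrak g$. Thus $H$ is definite on $\hat{\mathfrak l}^\circ$. Since $h((\mathfrak k+\mathfrak n)^\circ)\subset\hat{\mathfrak l}$, symmetry of $h$ gives $h(\hat{\mathfrak l}^\circ)\subset\mathfrak k\oplus\mathfrak n$.

Let $V$ be the projection of $h(\hat{\mathfrak l}^\circ)$ to $\mathfrak n$. Then $\mathfrak g=\hat{\mathfrak l}\oplus V$, and the decomposition $P=\hat{\mathfrak l}^\circ\oplus(\mathfrak k+V)^\circ$ is $H$-orthogonal. We identify $\hat{\mathfrak l}^\circ$ with $V$ and give it the inner product with $H=\frac12|v|^2$.

**Step 2: a reductive complement.** Write $\mathfrak z=\mathfrak c\oplus\mathfrak u$, where $\mathfrak c$ is the $K$-fixed part and $\mathfrak u=[\mathfrak k,\mathfrak z]$. By (T3), $\mathfrak c$ is central and $\mathfrak u$ is an ideal in $\mathfrak g$. We claim that $\mathfrak b=\hat{\mathfrak l}/\mathfrak u$ is reductive.

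Since $\mathfrak b/\mathfrak c=\mathfrak g/\mathfrak n$ is reductive, the radical $\mathfrak r$ of $\mathfrak b$ satisfies $[\mathfrak b,\mathfrak r]\subset\mathfrak c$. So $\mathfrak k+\mathfrak c+[\mathfrak b,\mathfrak b]$ centralizes $\mathfrak r$. For $p\in(\mathfrak k+V+\mathfrak u)^\circ=(\mathfrak b/\mathfrak k)^*$ we have $hp\in\hat{\mathfrak l}$, and centrality of $H$ gives $\langle p,[hp,\mathfrak r]\rangle=0$.

Replace $p$ by $p+\chi$, where $\chi$ annihilates $Y=\mathfrak k+\mathfrak n+[\mathfrak g,\mathfrak g]$. This gives $[h\chi,\mathfrak r]\subset\mathfrak k\cap\mathfrak c=0$. By (8) and bracket generation, the elements $h\chi$ span $\mathfrak g/Y$. Hence $\mathfrak r$ is central, which proves the claim.

The $\mathfrak b$-module $\mathfrak u$ is semisimple and has no invariants, so $H^1(\mathfrak b,\mathfrak u)=H^2(\mathfrak b,\mathfrak u)=0$ [HS]. The subalgebras complementary to $\mathfrak u$ in $\hat{\mathfrak l}$ therefore form a nonempty affine space, in which $K$ fixes a point $\mathfrak l$. This subalgebra is its own normalizer in $\hat{\mathfrak l}$, so it contains $\mathfrak k+\mathfrak c$. Thus
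$$\mathfrak g=\mathfrak l\oplus V\oplus\mathfrak u,$$
where $\mathfrak l$ is reductive and has the same orbits on $\mathfrak n^*$ as $\mathfrak k$.

**Step 3: the equations.** Put $U=\mathfrak u^*$ and $Z=\mathfrak z^*=\mathfrak c^*\oplus U$, and define $J:Z\to\mathfrak{so}(V)$ by the bracket of $\mathfrak n$. Write $p=(x,v,\zeta)$ with $x\in(\mathfrak l/\mathfrak k)^*$ and $\zeta\in U$. Then
$$H=H_0(x)+\langle x,C\zeta\rangle+\beta(\zeta)+\tfrac12|v|^2,$$
where $C:U\to\mathfrak l$ is $K$-equivariant and is determined modulo $\mathfrak k$. Put $\xi=dH_0(x)+C\zeta$. Since $\mathfrak l$ preserves $\beta$ and $|v|^2$, the tangent field (2) is
$$\langle\dot x,a\rangle=\langle x,[\xi,a]+C(a\zeta)\rangle\quad(a\in\mathfrak l),\qquad\dot\zeta=-\xi\zeta,\qquad\dot v=J_{(x|_{\mathfrak c},\zeta)}v-\xi v.$$
In particular, (3) holds for the action of $\mathfrak l$.

Given submodules with $U=U_1\oplus U'$, write $\zeta=y+\zeta'$. By (T2), the component of weight one in $y$ is also tangent:
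$$\langle\dot x,a\rangle=\langle x,[Cy,a]+C(ay)\rangle,\qquad\dot\zeta=-(Cy)\zeta,\qquad\dot v=(J_y-Cy)v. \tag{9}$$

For $\eta=(v,\zeta)$ we have $\mathfrak l=\mathfrak k+\mathfrak l_\eta$, so $\mathfrak l/\mathfrak k=\mathfrak l_\eta/\mathfrak k_\eta$. The algebra $\mathfrak l_\eta$ is reductive, because $\mathfrak l$ acts orthogonally. If $J_yv=0$, tangency of (9) gives $D\in\mathfrak k$ with $Cy+D\in\mathfrak l_\eta$ and $\langle x,[Cy+D,\mathfrak l_\eta]\rangle=0$. The component of weight zero in $\zeta$, at $v=0$, is treated in the same way. Hence
$$Cy\in\mathcal C_1(\mathfrak l_\eta,\mathfrak k_\eta)\ \text{ if }J_yv=0,\qquad\quad H_0\in\mathcal C_2(\mathfrak l_\zeta,\mathfrak k_\zeta). \tag{10}$$

**Step 4: the possible couplings.** Split $U$ into the kernel of $C$ modulo $\mathfrak k$, on which we take $C=0$, and irreducible summands. Let $U_1$ be one of the latter. Write $\mathfrak l=\mathfrak l_1\oplus\mathfrak l_2$, where $\mathfrak l_2$ is the kernel of the action on $U_1$. Let $\mathfrak k_1$ be the projection of $\mathfrak k$ to $\mathfrak l_1$.

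Apply (10) with $\eta=y\in U_1$, and apply Theorem A to $\mathfrak l_y=(\mathfrak l_1)_y\oplus\mathfrak l_2$. A special ideal of $\mathfrak k_y$ inside $\mathfrak l_2$ is an ideal of $\mathfrak k\cap\mathfrak l_2$, hence of $\mathfrak k$. So the generators of $\mathcal C_1(\mathfrak l_y,\mathfrak k_y)$ that come from $\mathfrak l_2$ are $K$-fixed.

Since $U_1$ is a nontrivial irreducible module, it follows that $C(U_1)\subset\mathfrak l_1+\mathfrak k$. We may thus assume that $C$ embeds $U_1$ in $\mathfrak l_1$. Now apply Lemma 4.3 to $\mathfrak k_1\subset\mathfrak l_1\subset\mathfrak{so}(U_1)$.

In case (1), $U_1$ is the adjoint module of a simple ideal $\mathfrak q$, and faithfulness gives $\mathfrak l_1=\mathfrak q=\mathfrak k_1$. We identify $U_1$ with $\mathfrak q$ by $C$. The intersection $\mathfrak k\cap\mathfrak q$ is a proper ideal of $\mathfrak q$, so it is zero. Call this coupling *adjoint*.

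Suppose that case (1) fails. The group of $\mathfrak k_1$ cannot contain $-1$, because $U_1$ embeds in $\mathfrak{so}(U_1)$. By (L1), $(\mathfrak l_1,\mathfrak k_1)$ is then $(\mathfrak{so}(7),\mathfrak g_2)$, or $(\mathfrak{so}(2n),\mathfrak{su}(n))$ with $n$ odd.

In the second case, $\mathbb C^n$ occurs in $\mathfrak{so}(2n)$ only for $n=3$. Then $(\mathfrak l_1)_y=\mathfrak{so}(5)$ has no linear entry in Table 1, so $Cy$ is $K$-fixed modulo $\mathfrak k$, a contradiction. In the first case, $(\mathfrak l_1)_y=\mathfrak{so}(6)$ must for the same reason contain a special ideal. Thus $\mathfrak k\cap\mathfrak l_1\ne0$, and so $\mathfrak k=\mathfrak g_2\oplus(\mathfrak k\cap\mathfrak l_2)$. Call this coupling *exceptional*.

**Step 5: an exceptional coupling splits off.** Let $W$ be an irreducible summand of $V$ or $U'$ on which $\mathfrak l_1=\mathfrak{so}(7)$ acts nontrivially. By Lemma 4.3, $W$ is $\mathbb R^7$ or $\mathbb R^7\otimes\mathbb R^2$. The $\mathfrak{so}(7)$-module $\mathfrak{so}(W)$ contains no copy of $\mathbb R^7$. Since $J$ is equivariant and its operators preserve all summands of $V$, we get $J(U_1)=0$.

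If such a $W$ exists, apply (10) to $\eta=y+w$, where $w\in W$ is a tensor of rank one whose $\mathbb R^7$-factor is independent of $y$. Then $\mathfrak l_\eta$ is the sum of $\mathfrak{so}(5)$ and a subalgebra of $\mathfrak l_2$. Theorem A gives $Cy\in\mathfrak l_2+\mathfrak k$, a contradiction.

So $\mathfrak{so}(7)\ltimes\mathbb R^7$ is a direct summand of $\mathfrak g$, compatibly with $\mathfrak k$. The form $H$ splits by $G_2$-invariance. Hence $M$ is the product of $S^7\times\mathbb R^7$ and a GO space. By induction on the dimension, we may assume that all couplings are adjoint.

**Step 6: adjoint couplings.** Let $U_1=\mathfrak q$ be adjoint. Then (9) reads
$$\dot x=0,\qquad\dot y=0,\qquad\dot\zeta'=-y\zeta',\qquad\dot v=(J_y-y)v.$$
At each point this equals the field of some $D\in\mathfrak k$. The $\mathfrak q$-component of $D$ fixes both $y$ and $x|_{\mathfrak q}$. Since $\mathfrak k\cap\mathfrak q=0$, the restriction $x|_{\mathfrak q}$ is arbitrary. For $y\ne0$, Lemma 4.1 lets us choose it so that this component must vanish. Thus
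$$(-y\zeta',(J_y-y)v)\in\mathfrak l^{\mathfrak q}\cdot(\zeta',v)\qquad\text{for all }y,\zeta',v.$$
It follows that $U'$ contains no copy of $\mathfrak q$, and that (4) holds.

Apply Proposition 5.1 to the closure of the group generated by $\mathfrak l$ on $V\oplus Z$, with the coupled ideals marked and with $\beta$ extended by zero on $\mathfrak c^*$. We obtain a nil datum for $\mathfrak n$. In it, the sum $\mathfrak d$ of the coupled ideals is an ideal of $\mathfrak s$, and $Z_0=\mathfrak c^*\oplus U_0$ with $U_0\subset U$.

Write $\mathfrak l=\mathfrak l^\flat\oplus\mathfrak d$ and $\mathfrak k^\flat=\mathfrak k\cap\mathfrak l^\flat$. The algebra $\mathfrak k$ projects onto each simple ideal of $\mathfrak d$. By (T3) these are pairwise non-isomorphic $K$-modules, so $\mathfrak k$ projects onto $\mathfrak d$. Hence $\mathfrak l/\mathfrak k=\mathfrak l^\flat/\mathfrak k^\flat$ and $\mathfrak k\cap\mathfrak d=0$.

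Take a regular $\zeta\in\mathfrak d\subset U$, so that $\mathfrak l_\zeta=\mathfrak l^\flat\oplus\mathfrak t$ with $\mathfrak t$ a Cartan subalgebra of $\mathfrak d$. By (10) and Theorem A,
$$H_0=H'+q,\qquad H'\in\mathcal C_2(\mathfrak l^\flat,\mathfrak k^\flat),\quad q\in S^2\big(\mathfrak t\oplus\mathcal C_1(\mathfrak l^\flat,\mathfrak k^\flat)\big).$$
The elements of $\mathcal C(\mathfrak l^\flat,\mathfrak k^\flat)$ are central for $(\mathfrak l,\mathfrak k)$, hence $K$-invariant. So the image of $dq$ is a $K$-submodule. Its projection to $\mathfrak d$ is an ideal contained in $\mathfrak t$, hence zero. Therefore $H_0\in\mathcal C_2(\mathfrak l^\flat,\mathfrak k^\flat)$.

**Step 7: identification.** Let $L$ and $N$ be the simply connected groups of $\mathfrak l$ and $\mathfrak n$. Let $M_1=L/K_1$, where $K_1$ is the identity component of the preimage of $K$ in $L$. The algebra $\mathfrak l^\flat$ is transitive on $M_1$, and the action of $\mathfrak d$ commutes with it.

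The map $(gK_1,n)\mapsto ngK$ is equivariant under the transitive group $L\ltimes N$. It induces a covering $(M_1\times N)/\mathfrak c\to M$, hence a diffeomorphism. The function
$$H_0+\tfrac12|v|^2+\beta+\langle\mu,\zeta_{\mathfrak d}\rangle$$
is invariant under $L\ltimes N$ and agrees with $H$ at the base point. So it equals $H$.

Finally, replace $M_1$, $\mathfrak l^\flat$ and $H_0$ by $M_1\times U_0^*$, $\mathfrak l^\flat\oplus U_0^*$ and $H_0+\beta|_{U_0}$. Let the remaining ideals of $\mathfrak s$ act trivially on $M_1$. This is the standard space (1), and Theorem C is proved.

For a left-invariant structure on a simply connected nilpotent group $N$, we have $G=K\ltimes N$ by [KL]. Then $\mathfrak n$ is the Lie algebra of $N$, $\mathfrak l=\mathfrak k\oplus\mathfrak c$, and we may take $C=0$. Steps 1–3 and Proposition 5.1 give Theorem B. ∎
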